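\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\cl}[1]{\mathsf{#1}}

\begin{document}

\title{On Tight Hierarchies with One Bit of Advice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Probabilistic, quantum and other semantic models of computation are known to have time hierarchies when machines receive one bit of advice. The known theorems need at least a polynomial gap between the two time bounds, and the generic ones cover only a restricted range of bounds. We remove both limitations. For all constructible bounds with $t(n+1)\log t(n+1)=o(T(n))$, we show that $\cl{BPTIME}(t)/1\subsetneq\cl{BPTIME}(T)/1$. The same holds for one-sided and zero error, for quantum machines and for Arthur--Merlin games. For unambiguous time, for $\cl{NTIME}\cap\cl{coNTIME}$ and for space, the logarithm is not needed. The results extend to longer advice, and they follow from a cancellation principle for inclusions between classes with equal amounts of advice. We also show that equality of the two amounts is essential for a generic theorem: there are reasonable semantic models in which one more bit of advice makes up for any polynomial increase of a superpolynomial time bound.
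\end{abstract}

\section{Introduction}

We are concerned with hierarchy theorems, and in particular with how much additional time a probabilistic or quantum machine needs before it can decide a new language. For deterministic machines the answer goes back to Hartmanis, Hennie and Stearns \cite{HS65,HS66}: time $T$ is stronger than time $t$ as soon as $t\log t=o(T)$. For nondeterministic machines, the work of Cook \cite{Coo73}, of Seiferas, Fischer and Meyer \cite{SFM78} and of \v{Z}\'ak \cite{Zak83} gives the condition $t(n+1)=o(T(n))$.

These proofs simulate every machine in a list. In a \emph{semantic} model this is a problem, because a machine has to keep a promise (for instance, that its acceptance probability is never close to $1/2$), and a simulation of a machine that breaks the promise will break it too. It is not even known whether $\cl{BPTIME}(n)\neq\cl{BPP}$.

Barak \cite{Bar02} found that a little advice gets around the difficulty. He proved a hierarchy for $\cl{BPTIME}$ with $O(\log\log n)$ advice bits, where the promise only has to be kept under the correct advice. This was reduced to one bit by Fortnow and Santhanam \cite{FS04} and by Goldreich, Sudan and Trevisan \cite{GST11}. Fortnow, Santhanam and Trevisan \cite{FST05} treated one-sided error with one bit, and other models with more advice. Van Melkebeek and Pervyshev then handled all the usual models at once. They call a model \emph{reasonable} if it is efficiently closed under deterministic transducers and has an efficient universal machine which can be complemented, within the model, in exponential time.

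\begin{theorem}[van Melkebeek--Pervyshev \cite{vMP07}]\label{thm:vmp}
The following hold in every reasonable model.
\begin{itemize}
\item[(a)] For all integers $a\geq1$ and rationals $1\leq c<d$, some language is decidable in time $n^d$ with $a$ bits of advice, but not in time $n^c$ with $a$ bits of advice.
\item[(b)] For all constants $a$ and $c$, some language is decidable in polynomial time with one bit of advice, but not in time $n^c$ with $a$ bits of advice.
\end{itemize}
\end{theorem}

Their method also reaches some larger time bounds, under a growth condition and with a gap of the form $t(n^\delta)$ against $t(n)$, where $\delta>1$. For two-sided error there are further results for large bounds \cite{Bar02,LOS21}, all of which lose at least a polynomial. For space, Kinne and van Melkebeek \cite{KvM10} obtained tight one-bit hierarchies for randomized machines when the bound is at most linear, and weaker results for larger bounds and for general models. The survey \cite{FS07} describes the techniques involved. This line of work leaves the following question.

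\begin{center}
With one bit of advice, do semantic models have hierarchies\\
as tight as the classical ones, for every resource bound?
\end{center}

To our knowledge, it was open even whether $\cl{BPTIME}(n^2)/1$ differs from $\cl{BPTIME}(n^2\log^2n)/1$, and whether $\cl{ZPTIME}(2^n)/1$ differs from $\cl{ZPTIME}(4^n)/1$.

We answer the question positively. In Section~\ref{sec:cancel}, we show that when two classes have the same positive amount of advice, the advice can be cancelled from an inclusion between them, and that the resulting inclusion extends to certain promise problems. In Section~\ref{sec:tight}, we combine this with delayed diagonalization to obtain the hierarchies. The only loss is the cost of universal simulation, together with the shift from $n$ to $n+1$ which is familiar from the nondeterministic case. Thus part (a) of Theorem~\ref{thm:vmp} has a tight form at every bound. We use one closure property which \cite{vMP07} does not assume, (M2) below, and which the usual models all have. Finally, in Section~\ref{sec:more}, we show that part (b) behaves in the opposite way. As a statement about all reasonable models, it can neither be made tight nor be extended to superpolynomial bounds with a polynomial gap.

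Let us fix our conventions. Logarithms are in base $2$. The \emph{cost} of a computation is either its time or its work space, the choice being fixed throughout each statement. We charge at least $|x|$ time, or $\log|x|$ space, for a computation on input~$x$. Resource bounds $t,T$ are nondecreasing, at least $2$, and at least $n$ (for time) or $\log n$ (for space). They are also constructible, meaning that $t(n)$ can be computed from $1^n$ at deterministic cost $O(t(n))$.

A \emph{model} $\C$ is an effective list of machines $(M_i)_{i\geq1}$. On each input $x$, a machine $M$ has a cost, and it has a value $M(x)\in\bits$ if it keeps its promise on $x$. Otherwise $M(x)$ is undefined. We write $M(x)[s]=b$ when $M(x)=b$ and the cost is at most $s$. If there is no such $b$, then $M(x)[s]$ is undefined. We consider four properties of a model.

\begin{itemize}
\item[(M1)] Let $D$ be a deterministic machine which outputs either a bit or a query $y$, and let $M$ be a machine of the model. Some machine of the model returns the bit in the first case, and returns $M(y)$ in the second case provided that $M(y)$ is defined. Its cost is linear in the total cost of these computations.
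\item[(M2)] For any machines $M,M'$, some machine returns $M(x)\wedge M'(x)$ whenever both values are defined. Another returns $M(x)\vee M'(x)$ whenever both values are defined and they are not both $1$. The costs are linear in the total cost of $M$ and $M'$ on $x$.
\item[(M3)] Some machine $U$ satisfies $U(i,s,x)=M_i(x)[s]$ whenever the latter is defined, at cost $O(u(s))$ with a constant depending only on $i$. The \emph{overhead} $u$ is nondecreasing, with $u(s)\geq s$ and $u(2s)=O(u(s))$.
\item[(M4)] Some machine $S$ is defined on all inputs, has computably bounded cost, and satisfies $S(i,s,x)=1-M_i(x)[s]$ whenever the latter is defined.
\end{itemize}

Under (M1) and (M2), a deterministic computation may choose which of finitely many machines to call. Indeed, we can replace each call that is not chosen by the answer $0$ and take the disjunction.

A language $L$ is in $\C(t)/a$ if there are a machine $M$, a constant $c$ and strings $\alpha_n\in\bits^{a(n)}$ such that $M(x,\alpha_{|x|})[c\,t(|x|)]=L(x)$ for all $x$. Nothing is required under other advice. (It is customary to impose the resource bound under all advice strings. In the standard models a clock achieves this, so the classes are the same.) We say that $a$ is \emph{suitable for} $t$ if $1\leq a(n)<2^{n-1}$ for all large $n$, and $1^{a(n)}$ can be printed from $1^n$ at deterministic cost $O(t(n))$. Every positive constant is suitable for every~$t$.

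\section{Cancelling the advice}\label{sec:cancel}

A \emph{length-promise problem} is a partial function $F$ from strings to $\bits$ whose domain has the form $\{x : |x|\in P\}$, for an arbitrary set $P$ of integers. It is \emph{solvable in} $\C(t)$ if, for some $M$ and $c$, we have $M(x)[c\,t(|x|)]=F(x)$ on the domain of $F$. Languages are the special case in which $P$ contains every length.

The obstacle to simulating a machine with advice is that a wrong advice string may make it break its promise. We will arrange that there are no such strings. If a machine has to reproduce as many different behaviours as it has advice strings, then every one of its advice strings is in use.

\begin{theorem}\label{thm:cancel}
Let $\C$ and $\D$ be models satisfying (M1) and (M2), let $t=O(T)$, and let $a$ be suitable for $t$. If
\[
\C(T)/a\ \subseteq\ \D(t)/a,
\]
then every length-promise problem solvable in $\C(T)$ is solvable in $\D(t)$. When $a$ is a constant, the converse holds as well.
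\end{theorem}

\begin{proof}
Let $F$ be solvable in $\C(T)$, and let $P$ be its set of lengths. We will solve $F$ in $\D(t)$ on all sufficiently long inputs that begin with $1$. Inputs that begin with $0$ are treated symmetrically, short inputs are looked up in a table, and (M1) and (M2) combine the three cases.

Fix $n_0$ such that $1\leq a(n)<2^{n-1}$ for $n\geq n_0$. For such an $n$, let $z_0,\ldots,z_{a(n)}$ be the lexicographically first $a(n)+1$ strings of length $n$. They all begin with $0$. Call $\alpha\in\bits^{a(n)}$ \emph{allowed at $n$} if $\alpha=0^{a(n)}$ or $n\in P$. To each allowed $\alpha$ we attach a function $B_{n,\alpha}:\bits^n\to\bits$.
\begin{itemize}
\item If $\alpha=0^{a(n)}$, then $B_{n,\alpha}$ is $1$ on $z_0$ and $0$ elsewhere. We call this the \emph{idle} function.
\item Otherwise, $B_{n,\alpha}(z_j)$ is the $j$-th bit of $\alpha$ for $1\leq j\leq a(n)$, and $B_{n,\alpha}(x)=F(x)$ for every $x$ that begins with $1$. On all remaining strings, including $z_0$, the value is $0$.
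\end{itemize}
In both cases $\alpha$ can be read off from the values at $z_1,\ldots,z_{a(n)}$, so different strings $\alpha$ give different functions.

By (M1), a single machine of $\C$ computes $B_{n,\alpha}(x)$ from $(x,\alpha)$ at cost $O(T(n))$ whenever $\alpha$ is allowed. It locates $x$ among the $z_j$ with a counter, and it calls the machine for $F$ only when $\alpha\neq0^{a(n)}$, in which case $n\in P$. Hence \emph{every} choice of allowed strings $(\alpha_n)_{n\geq n_0}$ defines a language in $\C(T)/a$, namely the one that is given by $B_{n,\alpha_n}$ at each length $n\geq n_0$ and has no shorter members.

Let $M$ be a machine of $\D$ and $c$ an integer. Say that the pair $(M,c)$ \emph{covers} $n$ if for every $\alpha$ allowed at $n$ there is a $\beta\in\bits^{a(n)}$ such that
\begin{equation}\label{eq:cover}
M(x,\beta)[c\,t(n)]=B_{n,\alpha}(x)\qquad\text{for all }x\in\bits^n.
\end{equation}
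We claim that some pair covers all large $n$. If not, list the pairs and choose lengths $n_0<n_1<n_2<\cdots$ such that, for $k\geq1$, the $k$-th pair does not cover $n_k$. At length $n_k$ choose an allowed string for which no $\beta$ satisfies \eqref{eq:cover}, and at all other lengths choose the string of zeros. The resulting language is in $\C(T)/a$ and not in $\D(t)/a$, contrary to the hypothesis.

So fix such a pair, and let $n\in P$ be a length that it covers. All $2^{a(n)}$ strings $\alpha$ are allowed at $n$. Choose a $\beta$ as in \eqref{eq:cover} for each of them. The map $\alpha\mapsto\beta$ is injective because the functions $B_{n,\alpha}$ are distinct, and so it is a permutation of $\bits^{a(n)}$. Therefore, \emph{under every advice string}, $M$ keeps its promise and its cost bound on all inputs of length $n$, and computes one of the functions $B_{n,\alpha}$. Exactly one advice string gives the idle function.

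Put $\beta_0=0^{a(n)}$ and $\beta_1=1^{a(n)}$, which are distinct since $a(n)\geq1$. For every $x$ of length $n$ that begins with $1$, we have
\begin{equation}\label{eq:formula}
F(x)\ =\ M(x,\beta_0)\ \vee\ \bigl(M(z_0,\beta_0)\wedge M(x,\beta_1)\bigr).
\end{equation}
Indeed, if $\beta_0$ gives the idle function, then $M(x,\beta_0)=0$ and $M(z_0,\beta_0)=1$, while $\beta_1$ is not idle and so $M(x,\beta_1)=F(x)$. If $\beta_0$ does not give the idle function, then $M(x,\beta_0)=F(x)$ and $M(z_0,\beta_0)=0$. All three values in \eqref{eq:formula} are defined, and the two disjuncts are never both $1$. Since $a$ is suitable, the three queries can be printed at cost $O(t(n))$. By (M1) and (M2), one machine of $\D$ evaluates \eqref{eq:formula} at cost $O(t(n))$, without advice.

For the converse, let $a$ be constant and let $L\in\C(T)/a$ with advice $(\alpha_n)$. For each $\alpha\in\bits^a$, the restriction of $L$ to the lengths $n$ with $\alpha_n=\alpha$ is a length-promise problem solvable in $\C(T)$, hence in $\D(t)$. The advice tells us which of the resulting $2^a$ machines to call.
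\end{proof}

The alternative used in the middle of this proof is a familiar pattern in forcing: either a finite extension defeats a machine, or the machine behaves well on every continuation and its possible runs can be simulated side by side. Bienvenu and Downey \cite[Theorem 2.1]{BD18} use it for sparse oracles. The additional step here is the count, which excludes runs that break the promise.

\section{Tight hierarchies for time and space}\label{sec:tight}

It remains to separate length-promise problems. This is done by \v{Z}\'ak's delayed diagonalization \cite{Zak83}, which is known to apply to promise problems (see He \cite{He25} for the case of $\cl{BPTIME}$). We give the proof, since we need the promise to depend on the length alone.

\begin{lemma}\label{lem:zak}
Let $\C$ satisfy (M1)--(M4), and suppose that $u(t(n+1))=o(T(n))$. Then there is a length-promise problem $F$ which is solvable in $\C(T)$ but not in $\C(t)$. Moreover, $F(x)$ depends only on $|x|$.
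\end{lemma}

\begin{proof}
Use a pairing function to obtain a list $(i_k,c_k)_{k\geq0}$ in which every pair of positive integers occurs infinitely often. By (M4), there is a computable function of $m$ which bounds, for all $k\leq m$, the cost of printing the triple $(i_k,\,c_kt(2^m),\,1^{2^m})$ and running $S$ on it. Let $g$ be a time-constructible upper bound for this function, with $g(m)\geq2m$. Put
\[
m_0=1,\qquad m_{k+1}=g(m_k),\qquad n_k=2^{m_k}.
\]
Given $\ell=\lfloor\log(n+1)\rfloor$, we can list all the $m_k\leq\ell$ in $O(\ell)$ steps, because they grow geometrically and the last evaluation of $g$ can be cut off. So from $1^n$ we can find the $k$ with $n_k\leq n<n_{k+1}$, and decide whether $n=n_{k+1}-1$, in time $O(n)$ and space $O(\log n)$.

Let $N$ be the machine which returns $0$ on $1^n$ for $n<n_0$ and which, for $n_k\leq n<n_{k+1}$, makes the following call:
\[
N(1^n)=
\begin{cases}
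U\bigl(i_k,\ c_kt(n+1),\ 1^{n+1}\bigr)&\text{if }n<n_{k+1}-1,\\
S\bigl(i_k,\ c_kt(n_k),\ 1^{n_k}\bigr)&\text{if }n=n_{k+1}-1.
\end{cases}
\]
It exists by (M1) and (M2). Let $P$ be the set of $n$ for which $N(1^n)[T(n)]$ is defined, and put $F(x)=N(1^{|x|})$ for $|x|\in P$. Then $F$ is solvable in $\C(T)$.

Suppose that $M_i$ solves $F$ at cost $c\,t$. Take a large $k$ with $(i_k,c_k)=(i,c)$, and let $b=S(i,\,c\,t(n_k),\,1^{n_k})$. We show by downward induction that $N(1^n)[T(n)]=b$ for $n_k\leq n<n_{k+1}$.

For $n=n_{k+1}-1$, the call to $S$ is defined and costs $O(g(m_k))=O(\log n)$. The whole computation thus costs $O(t(n))$, which is at most $T(n)$ when $k$ is large. Now let $n<n_{k+1}-1$ and assume the claim for $n+1$. Then $n+1\in P$, so $M_i(1^{n+1})[c\,t(n+1)]=b$. By (M3), $N(1^n)=b$ at cost $O(u(t(n+1)))$, with a constant depending only on $i$ and $c$. This is again at most $T(n)$ when $k$ is large.

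In particular $n_k\in P$ and $M_i(1^{n_k})[c\,t(n_k)]=b$. But then (M4) gives $b=1-b$.
\end{proof}

Our main result is now immediate.

\begin{theorem}\label{thm:main}
Let $\C$ satisfy (M1)--(M4) with overhead $u$. If $u(t(n+1))=o(T(n))$, then for every $a$ suitable for $t$, and in particular for $a=1$,
\[
\C(t)/a\ \subsetneq\ \C(T)/a.
\]
\end{theorem}

\begin{proof}
The inclusion is clear. If it were an equality, Theorem~\ref{thm:cancel} with $\D=\C$ would make the problem of Lemma~\ref{lem:zak} solvable in $\C(t)$.
\end{proof}

Let us apply this to the usual classes, defined by multitape Turing machines. Zero-error machines obey a worst-case bound and may give up with probability at most $1/2$. A machine for $\cl{NTIME}\cap\cl{coNTIME}$ is a pair of nondeterministic machines, with the promise that exactly one of them accepts. A machine for $\cl{BQTIME}$ deterministically prints a quantum circuit over a fixed finite universal set of algebraic gates containing the NOT and Toffoli gates, and its cost is the printing time. Space-bounded machines halt on all paths.

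\begin{corollary}\label{cor:standard}
Let $a$ be suitable for $t$. We have $\C(t)/a\subsetneq\C(T)/a$ in each of the following cases.
\begin{itemize}
\item[(i)] $\C$ is $\cl{BPTIME}$, $\cl{RTIME}$, $\cl{ZPTIME}$, $\cl{BQTIME}$, $\cl{MATIME}$ or $\cl{AMTIME}$, and
\[
t(n+1)\log t(n+1)=o(T(n)).
\]
\item[(ii)] $\C$ is $\cl{UTIME}$, $\cl{NTIME}$ or $\cl{NTIME}\cap\cl{coNTIME}$, and $t(n+1)=o(T(n))$.
\item[(iii)] $\C$ is $\cl{BPSPACE}$, $\cl{RSPACE}$, $\cl{ZPSPACE}$ or $\cl{USPACE}$, and $t(n+1)=o(T(n))$.
\end{itemize}
\end{corollary}

\begin{proof}
Property (M1) is composition, where in the case of space the bits of the query are recomputed when needed. For (M2) in the probabilistic, quantum and interactive models, reduce the error by a constant number of repetitions and run both machines. In the nondeterministic and unambiguous models, a conjunction runs the two machines in turn and a disjunction guesses which one to run. The latter preserves unambiguity because the two machines do not both accept. For $\cl{NTIME}\cap\cl{coNTIME}$, apply the dual operation to the second components. In all these models it is decidable whether $M_i(x)[s]=b$, which gives (M4).

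For (M3) in case (i), the simulation of Hennie and Stearns \cite{HS66} has overhead $s\log s$. We apply it to the probabilistic machine, the verifier or the circuit printer, leaving the random bits and messages unchanged. In case (ii) we use the simulation of Book, Greibach and Wegbreit \cite{BGW70}: guess the states, scanned symbols and moves of an accepting run of at most $s$ steps, and check them one tape at a time. This has linear overhead, and each accepting run corresponds to exactly one successful guess. In case (iii), direct simulation has linear overhead.
\end{proof}

For example, with one bit of advice on each side, $\cl{BPTIME}(n^2)$ differs from $\cl{BPTIME}(n^2\log^2n)$, $\cl{ZPTIME}(2^n)$ differs from $\cl{ZPTIME}(n^22^n)$, and $\cl{UTIME}(n)$ differs from $\cl{UTIME}(n\log^*n)$. Part (iii) has no upper restriction on the space bound. For randomized machines and at most linear space it is weaker than the results of \cite{KvM10}, whose lower bounds tolerate more advice.

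\begin{remark}
In these models the separating language can be taken to be decidable. The problem $F$ of Lemma~\ref{lem:zak} and its domain are computable, so it is decidable whether a pair covers a length. Since $F$ is not solvable in $\C(t)$, every pair fails to cover infinitely many lengths, and the lengths used in the proof of Theorem~\ref{thm:cancel} can be found by search.
\end{remark}

Theorem~\ref{thm:cancel} also lets us compare different models. The complementation argument in the next proof was used for promise classes in \cite{KPST20}, where it is credited to Santhanam.

\begin{corollary}
Let $a$ be suitable for $t$. If $t(n+1)\log t(n+1)=o(T(n))$, then $\cl{ZPTIME}(T)/a\not\subseteq\cl{RTIME}(t)/a$. If $t(n+1)=o(T(n))$, then $(\cl{NTIME}\cap\cl{coNTIME})(T)/a\not\subseteq\cl{NTIME}(t)/a$.
\end{corollary}

\begin{proof}
Take $F$ from Lemma~\ref{lem:zak} for $\cl{ZPTIME}$. Both $F$ and $1-F$ are solvable in $\cl{ZPTIME}(T)$. If the first inclusion held, both would be solvable in $\cl{RTIME}(t)$ by Theorem~\ref{thm:cancel}, so $F$ would be solvable in $\cl{ZPTIME}(t)$. The second statement is proved in the same way.
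\end{proof}

A similar count works when the machines have no advice but may fail on some inputs. Say that $L$ is in $\C(t)$ \emph{with $e$ errors} if, for some $M$ and $c$, the equation $M(x)[c\,t(n)]=L(x)$ holds for all but at most $e(n)$ strings $x$ of each length $n$. Hierarchies of this kind are known for $\cl{BPTIME}$ \cite{FS04} and for Arthur--Merlin games \cite{Per07}, and those of \cite{Per07} allow the faster machine many more errors than the slower one. If we ask only for equal numbers of errors, we get all models, including the zero-error and unambiguous ones.

\begin{proposition}
Under the hypotheses of Lemma~\ref{lem:zak}, let $1\leq e(n)<2^n$ for all large $n$. Then some language is in $\C(T)$ with $e$ errors, but not in $\C(t)$ with $e$ errors.
\end{proposition}

\begin{proof}
Let $F$ and $P$ be as in the lemma. For every pair $(M,c)$ there are infinitely many $n\in P$ such that $M(1^n)[c\,t(n)]$ is undefined or differs from $F(1^n)$, since otherwise (M1) would make $F$ solvable in $\C(t)$. Assign a separate large length $n$ of this kind to each pair. At that length put $L(1^n)=F(1^n)$, select $e(n)$ other strings, and define $L$ on them so as to disagree with $M$ wherever $M$ has a value. Let $L$ be $0$ everywhere else. Each pair makes at least $e(n)+1$ errors at its assigned length.

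Now consider the machine which calls $F$ on the long strings $1^n$ and rejects everything else. At an assigned length it can fail only on the $e(n)$ selected strings, and at any other length only on $1^n$.
\end{proof}

\section{How much is one more bit worth?}\label{sec:more}

The count in Theorem~\ref{thm:cancel} breaks down if the faster machine has one more bit of advice than the slower one. Since Theorem~\ref{thm:vmp}(b) allows any constant number of extra bits, one might expect a better argument to give the same for Theorem~\ref{thm:main}. We show that no argument valid for all reasonable models can do so. In this section the cost is time.

\begin{theorem}\label{thm:model}
In each of the following cases there is a model $\C$ with the stated property which satisfies (M1)--(M4), with overhead $s\log s$ and with $S$ running in time $2^{O(s)}\,\mathrm{poly}(|i|+|x|)$.
\begin{itemize}
\item[(i)] If $t(n)\geq n^{g(n)}$ for some computable, nondecreasing and unbounded $g$, then $\C(t^d)/a\subseteq\C(t)/(a+1)$ for all constants $d\geq1$ and $a\geq0$.
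\item[(ii)] If $t\leq T\leq t^{1+o(1)}$, then $\C(T)/a\subseteq\C(t)/(a+1)$ for all constants $a\geq0$.
\end{itemize}
\end{theorem}

The machines of the model will query a partial oracle, with the promise that they stay inside its domain, as in the smart reductions of Grollmann and Selman \cite{GS88}. The oracle stores the result of each slow computation in one of two places, and the extra advice bit says which. The difficulty is (M4). A computation may depend on a stored result for longer inputs, which depends on one for still longer inputs, and so on, and we need these chains to be short. We choose each storage place so as to block at least half of the computations waiting for it, counted by weight. The resulting bound on the chains is the usual bound on the number of light edges along a path in a tree \cite{ST83}.

\begin{proof}
We first choose a time bound $H\geq t$ such that $t^d=o(H)$ for all $d$ in case (i), and $T=o(H)$ in case (ii). We require that for all large $n$ there be a real $\rho\geq1$ with
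\begin{equation}\label{eq:rho}
\rho^{5\log n}\log t(n)\leq t(n)
\qquad\text{and}\qquad
H(k)\leq t(k)^{\rho}\ \text{ for all } n\leq k\leq2^{t(n)}.
\end{equation}
In case (i), let $r\geq1$ be a nondecreasing unbounded integer function, computable from $1^n$ in linear time, which grows so slowly that $r(2^{t(n)})\leq g(n)$ for all large $n$. Take $H=t^r$ and $\rho=g(n)$. In case (ii), take $H(n)=T(n)\lceil\log(n+2)\rceil$ and $\rho=\sup_{k\geq n}\log H(k)/\log t(k)$, which tends to $1$. In both cases $\rho^{5\log n}=n^{5\log\rho}=t(n)^{o(1)}$, so \eqref{eq:rho} holds.

\medskip
\noindent\textbf{The model.} The machines $M_i$ are the deterministic multitape machines with two oracles. One is the $\cl{PSPACE}$-complete set $\cl{QBF}$, and the other is a partial Boolean function $\Pi$ built below. Queries are written on a write-only tape which is erased after each query. The value $M_i(x)$ is defined if the computation halts and all its queries to $\Pi$ lie in the domain of $\Pi$.

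Whatever $\Pi$ is, (M1) and (M2) hold, and (M3) holds by \cite{HS66}. We will ensure that the domain and the values of $\Pi$ are computable in space $2^{O(|q|)}$ on input $q$. Then $M_i(x)[s]$ can be determined in space $2^{O(s)}\mathrm{poly}(|i|+|x|)$. So it can be determined in time polynomial in this bound with one query to $\cl{QBF}$, which gives (M4).

\medskip
\noindent\textbf{The construction.} A \emph{task of length $n\geq2$} is a triple $\nu=(i,n,\alpha)$, where $1\leq i\leq n$ and $\alpha$ is a string with $|\alpha|\leq\log n$. Its \emph{weight} is $1/(2n^4)$. There are at most $2n^2$ tasks of length $n$, so the total weight of all tasks is less than $1$. For $b\in\bits$ and $x\in\bits^n$, let $q(\nu,b,x)$ be a standard encoding of $(i,\alpha,b,x,0^{t(n)})$. It has length at least $t(n)$ and can be written in time $O(t(n))$. Only strings of this form will enter the domain of $\Pi$.

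At a given moment of the construction, $\nu$ is \emph{ready} if, for every $x\in\bits^n$, the computation of $M_i$ on $(x,\alpha)$ halts within $H(n)$ steps and uses only values of $\Pi$ which have already been defined. To \emph{settle} a ready task \emph{with key $b$} is to define
\[
\Pi(q(\nu,b,x))=M_i(x,\alpha)\qquad\text{for all }x\in\bits^n.
\]
A task is settled at most once, so the strings $q(\nu,1-b,x)$ then stay outside the domain forever. As $\Pi$ only grows, a ready task stays ready and its computations do not change.

We start with $\Pi$ empty. At stage $m\geq2$, let $V$ be the set of unsettled tasks of length at most $m$, and proceed in three steps.
\begin{itemize}
\item[(a)] For each $\nu\in V$ which is not ready, consider the least $x$ witnessing this. If the computation on $x$ is stopped, within its time limit, by a query $q(\mu,b,y)$ with $\mu\in V$, draw an arrow from $\nu$ to $\mu$ with label $b$. Let $\Phi$ consist of the ready tasks in $V$ and the tasks from which a path of arrows leads to one of them. Each task has at most one outgoing arrow and ready tasks have none, so $\Phi$ is a forest whose roots are the ready tasks.
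\item[(b)] For $\mu\in\Phi$, let $W(\mu)$ be the total weight of $\mu$ and its descendants. Let $W_b(\mu)$ be the sum of $W(\nu)$ over the children $\nu$ of $\mu$ whose arrow has label $b$. Let $b(\mu)$ be the bit $b$ that minimizes $W_b(\mu)$, with $0$ in case of a tie. Thus $W_{b(\mu)}(\mu)\leq W(\mu)/2$.
\item[(c)] As long as some unsettled task in $\Phi$ is ready, settle the least such task $\mu$ with key $b(\mu)$.
\end{itemize}
The arrows, and the keys of tasks which were not settled, are discarded at the end of the stage.

\medskip
\noindent\textbf{Claim 1.} \emph{If $\nu\in V$ becomes ready during step (c), then it has an arrow with label $b(\mu)$ to a task $\mu$ settled earlier in the same stage.}

The computation considered in step (a) cannot have run out of time, since it would then always do so. Hence it was stopped by a query outside the domain, and this query has entered the domain during step (c). The query is therefore $q(\mu,b(\mu),y)$ for some $\mu\in\Phi$ settled in this stage, and the arrow was drawn. This proves the claim.

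In particular such a $\nu$ is in $\Phi$. So at the end of stage $m$ every ready task of length at most $m$ is settled. It follows that the roots at stage $m$ all have length exactly $m$.

\medskip
\noindent\textbf{Claim 2.} \emph{For all large $n$, if a task of length $n$ is settled at stage $m$, then $H(m)\leq2^{t(n)}$.}

Let $\nu_0$ be the task and let $\nu_0\to\nu_1\to\cdots\to\nu_h$ be its path to a root. By Claim 1 and induction, every $\nu_j$ is settled in this stage, and the arrow from $\nu_j$ to $\nu_{j+1}$ has label $b(\nu_{j+1})$. Hence $W(\nu_j)\leq W(\nu_{j+1})/2$ for $j<h$, and so
\[
\frac1{2n^4}\leq W(\nu_0)\leq2^{-h}.
\]
For large $n$ this gives $h+1\leq5\log n$.

Let $k_j$ be the maximum of $n$ and the length of $\nu_j$, so that $k_0=n$ and $k_h=m$. The query behind the arrow from $\nu_j$ is written in at most $H(k_j)$ steps, and its size is at least the value of $t$ at the length of $\nu_{j+1}$. Since also $t(n)\leq H(k_j)$, we get $t(k_{j+1})\leq H(k_j)$.

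Take $\rho$ as in \eqref{eq:rho}. We show by induction on $j\leq h$ that
\[
\log t(k_j)\leq\rho^{j}\log t(n)\qquad\text{and}\qquad\log H(k_j)\leq\rho^{j+1}\log t(n).
\]
The first inequality is trivial for $j=0$, and for $j>0$ it follows from the second inequality for $j-1$. Together with \eqref{eq:rho}, it implies $k_j\leq t(k_j)\leq2^{t(n)}$. So $H(k_j)\leq t(k_j)^\rho$, which yields the second inequality. For $j=h$ we obtain $\log H(m)\leq\rho^{5\log n}\log t(n)\leq t(n)$, as claimed.

\medskip
\noindent\textbf{Claim 3.} \emph{The first $m$ stages can be carried out in space $H(m)^{O(1)}$.}

We store only the current forest and the list of settled tasks, in order of settlement and with their keys. There are $O(m^3)$ tasks of length at most $m$, and sums of their weights are rationals with $m^{O(1)}$ bits. The list determines the current domain of $\Pi$. When a value $\Pi(q(\nu,b,x))$ is needed, we recompute it by running the corresponding machine. That computation only queries tasks settled before $\nu$, so the recursion has depth $O(m^3)$. Each level, including its queries to $\cl{QBF}$, takes space $H(m)^{O(1)}$. Readiness is tested by cycling through the inputs $x$. Since $m\leq H(m)$, the claim follows.

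\medskip
To evaluate $\Pi$ on a string $q$ belonging to a task of length $n$, run all the stages $m$ with $H(m)\leq2^{t(n)}$. By Claim 2, a task of length $n$ which is not settled by then never will be, apart from finitely many exceptions which we keep in a table. By Claim 3 this takes space $2^{O(t(n))}\leq2^{O(|q|)}$. Thus (M4) holds.

Finally, let $L$ be decided by $M_i$ in time $o(H)$ with advice strings $\alpha_n$ of constant length $a$. For large $n$, the triple $\nu=(i,n,\alpha_n)$ is a task, and its computations halt within $H(n)$ steps. They use finitely many values of $\Pi$, so $\nu$ is eventually ready, and it is then settled with some key $b_n$. Given the advice $\alpha_nb_n$, a machine decides $L(x)$ in time $O(t(n))$ by the single query $q(\nu,b_n,x)$. Hence $L\in\C(t)/(a+1)$.
\end{proof}

Together with Theorem~\ref{thm:main}, this determines the value of one bit in these models. For instance, for $t=n^{\lceil\log n\rceil}$ or $t=2^n$ there is a reasonable model in which
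\[
\C(t)/1\ \subsetneq\ \C(t^2)/1\ \subsetneq\ \C(t^3)/1\ \subsetneq\ \cdots\ \subseteq\ \C(t)/2.
\]
By Theorem~\ref{thm:vmp}(b), no reasonable model has such a chain when $t$ is a polynomial.

The models of Theorem~\ref{thm:model} are built for the purpose, and the theorem does not say that a standard class behaves in this way. We do not know whether $\cl{BPTIME}(n^2\log^2n)/1$ is contained in $\cl{BPTIME}(n^2)/2$. Our method also leaves open the problem of a hierarchy for $\cl{BPTIME}$ without advice, since the proof of Theorem~\ref{thm:cancel} needs at least two advice strings.

\end{document}
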